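\documentclass[11pt,leqno,a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\ep}{\varepsilon}
\newcommand{\qed}{\hfill\rule{2.3mm}{2.3mm}\medskip}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\title{Null controllability of parabolic systems with nonlinear coupling terms: a finite-dimensional criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study semilinear systems of heat equations in which a localized control enters only some of the equations. Such a system is shown to be locally null controllable in any time as soon as the weighted homogeneous principal part of its coupling defines a controllable ordinary differential equation. For cascades of any length with one control, we obtain a necessary and sufficient parity condition, the optimal H\"older exponents in the cost, and global results. In particular, a conjecture of Coron and Guilleron on odd power couplings holds, and for any number of equations.
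\end{abstract}

\section{Introduction}

The number of localized forces needed to bring a system of diffusing species to rest depends on how the species are coupled. Fix a bounded connected open set $\Omega\subset\R^N$ of class $C^2$ and a nonempty open set $\omega\subset\Omega$. For linear systems with constant coefficients, null controllability from $\omega$ is characterized by a condition of Kalman type \cite{ABDG}, and linear cascades of any length are treated in \cite{GT}.

Our subject is the nonlinear system
\begin{equation}\label{sys}
\left\{\begin{array}{ll}
u_t-D_1\Delta u=g(u,v)+h1_\omega&\text{in }(0,T)\times\Omega,\\[1mm]
v_t-D_2\Delta v=f(u,v)&\text{in }(0,T)\times\Omega,\\[1mm]
u=0,\quad v=0&\text{on }(0,T)\times\partial\Omega.
\end{array}\right.
\end{equation}
The state is $y=(u,v)\in\R^m\times\R^{n-m}$, where $1\le m<n$, and the control $h$ takes values in $\R^m$. The matrix $D=\mathrm{diag}(D_1,D_2)=\mathrm{diag}(d_1,\dots,d_n)$ has positive diagonal entries. The map $F=(g,f)$ belongs to $C^\infty(\R^n;\R^n)$ and $F(0)=0$. We write $|\cdot|$ for the maximum norm of a vector and $\|\cdot\|_\infty$ for the $L^\infty$ norm in space or in space-time. A control $h\in L^\infty$ \emph{steers $y_0\in L^\infty(\Omega)^n$ to $0$ in time $T$} if \eqref{sys} has a bounded weak solution with $y(0)=y_0$ and $y(T)=0$. Bounded solutions are unique.

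When the linearization at $0$ is not controllable, the results known to us concern two or three equations. Coron, Guerrero and Rosier \cite{CGR} proved local null controllability for $n=2$ and $f=u^3+Rv$, and also for $f=u^2+Rv$ with complex unknowns. Further couplings of two equations were handled by Coron, Guerrero, Martin and Rosier \cite{CGMR}. Le Balc'h \cite{LB} obtained a global result, with an estimate of the cost, for $g=0$ and $f=u^{2k+1}$, as well as a local result for certain couplings of product form. Le Balc'h and Takahashi \cite{LBT} treated $g=au^{N_1}$ and $f=bu^{N_2}+cv^{N_3}$, with $b\neq0$ and $N_2$ odd. For three equations, Coron and Guilleron \cite{CG} proved global null controllability of the cascade with two cubic couplings, and conjectured that the cubes can be replaced by arbitrary odd powers. We are not aware of an earlier proof of this conjecture, nor of a result for longer cascades with such couplings.

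We shall give a criterion that applies to any number of equations. It has two parts.
\begin{itemize}
\item[(H1)] There are real weights $r_1,\dots,r_n>1$ such that, for every $i>m$, the Taylor series of $F_i$ at $0$ contains no monomial $y^\alpha$ with $r\cdot\alpha<r_i-1$.
\end{itemize}
Let $P_i$ be the sum of the terms of this series for which $r\cdot\alpha=r_i-1$. We call the polynomial map $P=(P_{m+1},\dots,P_n)$ the \emph{principal part} of $f$.
\begin{itemize}
\item[(H2)] The finite-dimensional system
\begin{equation}\label{ode}
\dot v=P(u,v),
\end{equation}
with state $v\in\R^{n-m}$ and control $u\in\R^m$, is controllable: any state can be joined to any other, in some finite time, by a control of class $L^\infty$.
\end{itemize}
These conditions involve neither $g$ nor $D$. The main theorem is the following.

\begin{thm}\label{main}
Assume {\rm(H1)} and {\rm(H2)}. There exist $C>0$ and $\theta>0$ such that, for every $T>0$, every $y_0\in L^\infty(\Omega)^n$ with
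$$\|y_0\|_\infty\le e^{-C(1+1/T)}$$
is steered to $0$ in time $T$ by a control $h$ for which
$$\|h\|_\infty+\|y\|_\infty\le\|y_0\|_\infty^\theta .$$
The constants depend on $F$ only through $r$, $P$ and upper bounds for finitely many derivatives of $F$ on $\{|y|\le2\}$.
\end{thm}

For $f=u^3+Rv$, take $r=(2,7)$. Then \eqref{ode} reads $\dot v=u^3$, and we recover the main theorem of \cite{CGR}, now with small controls. The appendix gives a simple test for (H2). It covers complex cascades with arbitrary exponents, and also systems that are not cascades, such as
\begin{equation}\label{example}
\begin{array}{ll}
u_t-\Delta u=h1_\omega,\qquad &v_{1,t}-\Delta v_1=u^3,\\[1mm]
v_{2,t}-\Delta v_2=u^5,&v_{3,t}-\Delta v_3=v_1v_2 .
\end{array}
\end{equation}

\begin{rem}
One cannot replace $P$ by $f$ in {\rm(H2)}. Let $(\lambda_1,\varphi_1)$ be the first Dirichlet eigenpair of $-\Delta$, with $\varphi_1>0$, and consider
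$$v_{1,t}-\Delta v_1=u^3,\qquad v_{2,t}-2\Delta v_2=u^3+\lambda_1v_2 .$$
Without the Laplacians this system is controllable, by Kalman's test. With them, $I=\int_\Omega(v_1-v_2)\varphi_1$ satisfies $\dot I=-\lambda_1I$ for every $u$. This is the obstruction found in \cite{ABDG} for linear systems.
\end{rem}

In general we claim only that (H1) and (H2) are sufficient. More can be said about cascades with one control, by which we mean systems
\begin{equation}\label{cascade}
\left\{\begin{array}{ll}
y_{1,t}-d_1\Delta y_1=F_1(y_1,\dots,y_n)+h1_\omega,\\[1mm]
y_{i,t}-d_i\Delta y_i=F_i(y_{i-1},y_i,\dots,y_n),&2\le i\le n,
\end{array}\right.
\end{equation}
with Dirichlet conditions. For $i\ge2$, let $\gamma_i(s):=F_i(s,0,\dots,0)$, and let $k_i\in\{1,2,\dots,\infty\}$ be the order of vanishing of $\gamma_i$ at $0$. A chain of reversible reactions $k_iA_{i-1}\rightleftharpoons l_iA_i$ with mass action kinetics leads to a system of this form. When the $k_i$ are finite, we put
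$$\kappa_1:=1,\qquad \kappa_i:=k_2\cdots k_i,\qquad [y_0]:=\max_{1\le i\le n}\|y_{0,i}\|_\infty^{1/\kappa_i}.$$

\begin{thm}\label{thcascade}
For the system \eqref{cascade}, the following statements are equivalent.
\begin{itemize}
\item[\rm(a)] The orders $k_2,\dots,k_n$ are finite and odd.
\item[\rm(b)] For every $T>0$ there is $\theta>0$ such that every small enough $y_0\in L^\infty(\Omega)^n$ is steered to $0$ in time $T$ by a control with $\|h\|_\infty\le\|y_0\|_\infty^\theta$.
\end{itemize}
If they hold, there is $C>0$ such that, for every $T>0$, every $y_0$ with $[y_0]\le e^{-C(1+1/T)}$ is steered to $0$ in time $T$ by a control with
\begin{equation}\label{cost}
\|h\|_\infty\le e^{C(1+1/T)}[y_0].
\end{equation}
For small $T$, none of the exponents $1/\kappa_i$, $i\ge2$, in this estimate can be increased.

If some $\gamma_i$ is nonnegative near $0$, or nonpositive near $0$, there are $T_0,\delta_0>0$ and arbitrarily small data that no control with $\|h\|_\infty\le\delta_0$ steers to $0$ in a time $T\le T_0$.
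\end{thm}

Thus, for analytic $F$, condition (a) is necessary and sufficient for small-time local null controllability with small controls. The next result concerns large data. It says that one control does as well as $n$ controls.

\begin{thm}\label{thglobal}
Assume that $k_2,\dots,k_n$ are finite and odd, and that $s\mapsto F_i(s,w)$ maps $\R$ onto $\R$ for every $i\ge2$ and every $w\in\R^{n-i+1}$. Suppose that $y_0\in L^\infty(\Omega)^n$ can be steered to $0$ in time $T'$ when a bounded control $H_i1_\omega$ is allowed in each of the $n$ equations of \eqref{cascade}. Then, for every $T>T'$, a single control $h\in L^\infty$ steers $y_0$ to $0$ in time $T$.
\end{thm}

\begin{cor}\label{corglobal}
Let $F_1=\ell_1(y_1)$ and $F_i=\gamma_i(y_{i-1})+\ell_i(y_i)$ for $i\ge2$. Assume that each $\ell_i$ is smooth, globally Lipschitz and zero at $0$, and that each $\gamma_i$ is smooth and vanishes at $0$ to a finite odd order. Let $T>0$. Then every $y_0\in L^\infty(\Omega)^n$ can be steered to $0$ in time $T$ if and only if every $\gamma_i$ maps $\R$ onto $\R$.
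\end{cor}

The conjecture of \cite{CG} is the case $n=3$, $d_i=1$, $\ell_i=0$, $\gamma_i(s)=s^{k_i}$.

The proofs in \cite{CGR,CG} linearize around an exact compactly supported trajectory. Building it requires smooth cube roots of expressions such as $V_t-\Delta V$, which becomes much harder when an equation is added. In \cite{LB,LBT}, one constructs controls for the heat equation whose odd roots are regular. Our argument extracts no roots. On a very short time interval, \eqref{sys} behaves like a family of copies of \eqref{ode} indexed by $x\in\omega$. We use this to imitate, with a small error, an impulse supported in $\omega$ and acting on \emph{all} the components. One impulse removes the low frequencies of the state, and dissipation then damps the others. Each cycle turns a state of size $\eta$ into one of size $\eta^{1+c}$, with $c>0$ fixed, and infinitely many cycles fit into a finite time.

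Several ingredients are borrowed. Homogeneous approximation is a classical tool in finite dimension \cite{Hermes,Sussmann}. We apply Coron's return method \cite{Coron92,CoronBook} to \eqref{ode}, and the loop that we use is of the kind studied by Sontag \cite{Sontag}. The alternation between control and dissipation is due to Lebeau and Robbiano \cite{LR}. Impulsive versions for linear equations appear in \cite{PWX,BP}, and \cite{Marbach} presents time-iteration methods in general. The elimination of auxiliary controls is in the spirit of \cite{GP} and \cite{AS}. The new step is the construction of the localized impulses, with a control of H\"older size and an error of higher order than the data.

Section \ref{sectraj} contains this construction. Theorem \ref{main} is deduced from it in section \ref{seclocal}. Cascades are studied in section \ref{seccascade}, and the appendix deals with (H2).

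\section{Construction of fast localized trajectories}\label{sectraj}

In this section and the next, (H1) and (H2) are assumed. Our solutions will stay in $\{|y|\le1\}$. We may therefore multiply $F$ by a fixed cutoff equal to $1$ on this set and supported in $\{|y|<2\}$, which affects neither (H1) nor $P$. The constants $C$, and the thresholds implicit in the words ``small enough'', may depend on $\Omega,\omega,D,r,P$, on bounds for finitely many derivatives of $F$, and on the sets and integers fixed in each statement. They do not depend on $\ep$, $\eta$, $T$ or the data. We put
$$r_-:=\min_i r_i,\qquad r_+:=\max_i r_i,\qquad \|a\|_{C^K}:=\max_{|\alpha|\le K}\|\partial^\alpha a\|_\infty .$$

A function $z:[0,t_*]\times\Omega\to\R^n$ is called \emph{localized} if it vanishes for $x$ outside a compact subset of $\omega$, and if $t\mapsto z(t,\cdot)$ is continuous and piecewise $C^1$ with values in $C^2(\overline\Omega)^n$. Its \emph{control} $h$ and its \emph{defect} $q$, with values in $\R^m$ and $\R^{n-m}$, are defined by
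\begin{equation}\label{defect}
z_t-D\Delta z-F(z)=(h,q).
\end{equation}
Both are supported in $\omega$. Fix a ball $\omega_0\Subset\omega$. This section is devoted to the following statement.

\begin{thm}\label{thfast}
There exist $K\in\N$ and $\beta\in(0,1)$ with the following property. If $\eta>0$ is small enough and $a\in C_c^\infty(\omega_0)^n$ satisfies $\|a\|_{C^K}\le\eta$, then there are $t_*\in(0,\eta^\beta]$ and a localized function $z$ on $[0,t_*]$ such that
$$z(0)=a,\qquad \|z(t_*)\|_\infty\le\eta^2,\qquad \|q\|_\infty\le\eta^2,\qquad \|z\|_\infty+\|h\|_\infty\le\eta^\beta .$$
\end{thm}

For $\ep>0$, let $\Lambda_\ep y:=(\ep^{r_1}y_1,\dots,\ep^{r_n}y_n)$. The definition of $P$ has two consequences. First, $P_i(\Lambda_\ep y)=\ep^{r_i-1}P_i(y)$, so that
\begin{equation}\label{scaling}
\text{if $y=(u,v)$ solves \eqref{ode}, then so does }s\mapsto\Lambda_\ep y(s/\ep).
\end{equation}
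Second, $P_i$ involves only the variables $y_j$ with $r_j\le r_i-1$. Hence \eqref{ode} is solved, forward or backward in time, by successive quadratures in the order of increasing weights.

We begin with a smooth family of null controls for \eqref{ode}.

\begin{lem}\label{lemloop}
There exist $\delta\in(0,1]$ and $W\in C^\infty([0,1]\times\{|\xi|\le\delta\};\R^n)$ such that each $W(\cdot,\xi)$ is a solution $(u,v)$ of \eqref{ode}, with
$$W(0,\xi)=\xi,\qquad W(1,\xi)=0,$$
and such that $\overline W:=W(\cdot,0)$ has compact support in $(0,1)$.
\end{lem}

\noindent\textbf{Proof of Lemma \ref{lemloop}.}
Fix a finite $p\ge1$ at least equal to the degree of $P$. By the quadratures, the end-point map $E_S:(v(0),u)\mapsto v(S)$ is a continuous polynomial map from $\R^{n-m}\times L^p(0,S)^m$ to $\R^{n-m}$. For fixed $u$, it is a diffeomorphism of $\R^{n-m}$.

We claim that $\partial_uE_S(0,u^1)$ is onto for some $S$ and some $u^1$. Suppose not, and fix $S$. Let $l<n-m$ be the maximal rank of the differential of $E:=E_S(0,\cdot)$, attained at $u^0$. The rank equals $l$ near $u^0$. By the constant rank theorem, there are a neighborhood $\mathcal N$ of $u^0$ and an $l$-dimensional affine subspace $Y$ such that $E(\mathcal N)\subset E(Y)$. The $n-m$ components of $E|_Y$ are polynomials in $l$ variables, so they are algebraically dependent. Thus there is a nonzero polynomial $Q$ such that $Q\circ E$ vanishes on $Y$, hence on $\mathcal N$, and hence everywhere since it is a polynomial map. The range of $E$ therefore has measure zero. Because the system can wait at $0$, every state reachable from $0$ lies in one of these ranges with $S$ an integer. This contradicts (H2), and the claim is proved.

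Using (H2), continue $u^1$ by a control that brings the state back to $0$. The flow along this second part is a diffeomorphism, so the differential in $u$ remains onto. After rescaling by \eqref{scaling}, we obtain $u^*\in L^p(0,1)^m$ such that $E_1(0,u^*)=0$ and $\partial_uE_1(0,u^*)$ is onto. By density, there are $\psi_1,\dots,\psi_{n-m}\in C_c^\infty(0,1)^m$ whose images under this differential form a basis. The implicit function theorem gives smooth real functions $c_j(v^0,u)$, defined near $(0,u^*)$ in $\R^{n-m}\times L^p$, such that
$$E_1\Big(v^0,\,u+\sum_jc_j(v^0,u)\psi_j\Big)=0 .$$
Choose $u^\sharp\in C_c^\infty(0,1)^m$ close to $u^*$ in $L^p$. For small $\xi=(\xi',\xi'')\in\R^m\times\R^{n-m}$, put $u_\xi(s):=u^\sharp(s)+(1-s)\xi'$. Let $W(\cdot,\xi)$ be the solution of \eqref{ode} with $v(0)=\xi''$ and with control $u_\xi+\sum_jc_j(\xi'',u_\xi)\psi_j$. It is smooth in $(s,\xi)$ and has the required values at $s=0$ and $s=1$. For $\xi=0$, the control vanishes near $s=0$ and $s=1$. So does $v$, by uniqueness, since $P(0)=0$.\qed

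We next compare $f$ with $P$. For $i>m$ and $0<\ep\le1$, set
$$f_i^\ep(w):=\ep^{1-r_i}F_i(\Lambda_\ep w).$$
Taylor's formula and (H1) give $F_i=P_i+\sum_\alpha y^\alpha G_{i\alpha}(y)$. Here the $G_{i\alpha}$ are smooth, and the sum runs over the $\alpha$ with $|\alpha|\le\lceil r_+\rceil$ and $r\cdot\alpha>r_i-1$. Consequently
$$f_i^\ep(w)-P_i(w)=\sum_\alpha\ep^{r\cdot\alpha-r_i+1}w^\alpha G_{i\alpha}(\Lambda_\ep w).$$
Hence there is $\mu\in(0,1]$, depending only on $r$, such that for every $l\in\N$ and every ball $B\subset\R^n$,
\begin{equation}\label{taylor}
\|f^\ep-P\|_{C^l(B)}\le C\ep^\mu .
\end{equation}

The following lemma improves the weighted size of a state by a fixed power of $\ep$, while the defect is of arbitrarily high order.

\begin{lem}\label{lemstep}
Let $\omega'\Subset\omega''\Subset\omega$ be open sets, and let $K\ge2$ and $M\ge1$ be integers. There exist an integer $K'\ge K$ and $C>0$ such that the following holds. For every $\ep\in(0,1]$ and every $a\in C_c^\infty(\omega')^n$ with $\|\Lambda_\ep^{-1}a\|_{C^{K'}}\le\delta$, there is a localized function $z$ on $[0,\ep]$ with $z(0)=a$, $z(\ep)\in C_c^\infty(\omega'')^n$, and
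$$\|\Lambda_\ep^{-1}z(\ep)\|_{C^K}\le C\ep^\mu,\qquad \|q\|_\infty\le C\ep^M,\qquad \|z\|_\infty+\|h\|_\infty\le C\ep^{r_--1}.$$
\end{lem}

\noindent\textbf{Proof of Lemma \ref{lemstep}.}
Choose an integer $J\ge M/\mu$ and put $K':=K+2J$. Let $b=(b',b''):=\Lambda_\ep^{-1}a$. We denote by $X_l$ the space of continuous maps from $[0,1]$ to $C^l_b(\R^N)$, with scalar or vector values. Products of scalar functions in $X_l$ are bounded in $X_l$.

\emph{Step 1: a localized family of solutions of \eqref{ode}.} Take $\sigma\in C_c^\infty(\omega'';[0,1])$ equal to $1$ on $\omega'$. Put $\chi:=e^{1-1/\sigma}$ where $\sigma>0$, and $\chi:=0$ elsewhere. Extend $\overline W$ by zero to $\R$ and define
\begin{equation}\label{w0}
(U,V^0)(s,x):=W(s,b(x))-\overline W(s)+\Lambda_{\chi(x)}\overline W\big(s/\chi(x)\big),
\end{equation}
where the last term is $0$ if $\chi(x)=0$. For $x\in\omega'$, the right-hand side equals $W(s,b(x))$. For $x\notin\omega'$, it reduces to its last term, which solves \eqref{ode} by \eqref{scaling} and vanishes for $s=0$ and for $s\ge\chi(x)$. Therefore, for every $x$,
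$$\partial_sV^0=P(U,V^0),\qquad (U,V^0)(0,x)=b(x),\qquad (U,V^0)(1,x)=0 .$$
Moreover $(U,V^0)=0$ outside $\mathrm{supp}\,\sigma$.

Let us check the regularity of the last term in \eqref{w0}. Since $\overline W$ has compact support,
$$\big|\tau^l\partial_\tau^l\partial_s^j\big(\tau^{r_i}\overline W_i(s/\tau)\big)\big|\le C\tau^{r_i-j}\qquad(\tau>0).$$
On $\{\sigma>0\}$ we have $|\partial^\alpha\chi|\le C\sigma^{-2|\alpha|}\chi$, so the chain rule gives
$$\big|\partial_s^j\partial_x^\alpha\big(\chi^{r_i}\overline W_i(s/\chi)\big)\big|\le C\sigma^{-2|\alpha|}\chi^{r_i-j}.$$
For $j\in\{0,1\}$, the right-hand side is $O(\sigma^l)$ for every $l$, because $r_i>1$. The extension by zero and its $s$-derivative thus belong to every $X_l$. It follows that $(U,V^0)$ and $\partial_s(U,V^0)$ belong to every $X_l$, and that their norms in $X_{K'}$ are at most $C$.

\emph{Step 2: correction of the diffusion and of the higher order terms.} For $G\in X_l$, let $\mathcal T(G)$ be the solution of
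$$\partial_sV=P(U,V)+G,\qquad V(0,\cdot)=b''.$$
It is given by successive quadratures. Hence, for $l\le K'$, the map $\mathcal T:X_l\to X_l$ is bounded and Lipschitz on bounded sets, uniformly in $b$. Also $\mathcal T(0)=V^0$. Put
$$\mathcal R(V):=(f^\ep-P)(U,V)+\ep D_2\Delta V.$$
If $l\le K'-2$ and $V,\widetilde V$ lie in a bounded subset of $X_{l+2}$, then \eqref{taylor} gives
\begin{equation}\label{Rest}
\|\mathcal R(V)\|_{X_l}\le C\ep^\mu,\qquad
\|\mathcal R(V)-\mathcal R(\widetilde V)\|_{X_l}\le C\ep^\mu\|V-\widetilde V\|_{X_{l+2}} .
\end{equation}
Define $V^j:=\mathcal T(\mathcal R(V^{j-1}))$ for $1\le j\le J$. Each $V^j$ is smooth in $x$. It vanishes outside $\mathrm{supp}\,\sigma$, because $\mathcal T$ and $\mathcal R$ are local in $x$ and $f^\ep(0)=P(0)=0$. By induction on $j$,
\begin{equation}\label{Vj}
\|V^j\|_{X_{K'-2j}}\le C,\qquad \|V^j-V^{j-1}\|_{X_{K'-2j}}\le C\ep^{j\mu}.
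\end{equation}
Finally,
\begin{equation}\label{residual}
\partial_sV^J-\ep D_2\Delta V^J-f^\ep(U,V^J)=\mathcal R(V^{J-1})-\mathcal R(V^J).
\end{equation}
By \eqref{Rest} and \eqref{Vj}, the right-hand side is bounded by $C\ep^{(J+1)\mu}\le C\ep^M$.

\emph{Step 3: return to the original variables.} Set $z(t,x):=\Lambda_\ep(U,V^J)(t/\ep,x)$. This function is localized, $z(0)=a$, and $\|z\|_\infty\le C\ep^{r_-}$. Since $U(1)=0$ and $V^0(1)=0$,
$$\Lambda_\ep^{-1}z(\ep)=\big(0,\,V^J(1)-V^0(1)\big),$$
and \eqref{Vj} bounds the $C^K$ norm of this function by $C\ep^\mu$. The component of the defect in the $i$-th equation is $\ep^{r_i-1}$ times the corresponding component of \eqref{residual}. For $i\le m$,
$$h_i=\ep^{r_i-1}\partial_sU_i-\ep^{r_i}d_i\Delta U_i-F_i(z),$$
and $|F_i(z)|\le C|z|$. This gives the bounds on $q$ and $h$.\qed

\noindent\textbf{Proof of Theorem \ref{thfast}.}
We apply Lemma \ref{lemstep} a fixed number of times, at decreasing scales. Put $\nu:=\mu/(2r_+)$, and choose integers $I$ and $M$ with $(1+\nu)^I\ge4r_+$ and $M>4r_+$. Choose open sets $\omega_0\Subset\omega_1\Subset\dots\Subset\omega_I\Subset\omega$. Let $K_I:=2$. For $j=I-1,\dots,0$, let $K_j$ be the integer $K'$ that Lemma \ref{lemstep} associates with $(\omega_j,\omega_{j+1},K_{j+1},M)$. We take $K:=K_0$ and
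$$\ep_0:=\eta^{1/(2r_+)},\qquad \ep_{j+1}:=\ep_j^{1+\nu}.$$

We construct $a_j\in C_c^\infty(\omega_j)^n$, for $0\le j\le I$, such that
\begin{equation}\label{induct}
\|\Lambda_{\ep_j}^{-1}a_j\|_{C^{K_j}}\le\delta .
\end{equation}
For $a_0:=a$, the left-hand side is at most $\ep_0^{-r_+}\eta=\eta^{1/2}$, so \eqref{induct} holds for small $\eta$. Given $a_j$ with $j<I$, Lemma \ref{lemstep} provides a localized function on $[0,\ep_j]$ that starts at $a_j$. Let $a_{j+1}$ be its final value. For small $\eta$,
$$\|\Lambda_{\ep_{j+1}}^{-1}a_{j+1}\|_{C^{K_{j+1}}}\le\ep_j^{-\nu r_+}\,C\ep_j^\mu=C\ep_j^{\mu/2}\le\delta .$$

Let $z$ be the concatenation of these $I$ functions, and let $t_*$ be its duration. For small $\eta$ we have
$$\|z(t_*)\|_\infty=\|a_I\|_\infty\le\ep_I\le\eta^2,\qquad \|q\|_\infty\le C\ep_0^M\le\eta^2 .$$
Moreover $t_*\le I\ep_0$ and $\|z\|_\infty+\|h\|_\infty\le C\ep_0^{r_--1}$. The theorem follows with $\beta:=\min(1,r_--1)/(4r_+)$.\qed

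\section{Local null controllability}\label{seclocal}

After the truncation, $F$ is globally Lipschitz, and $|F(y)-Ay|\le C|y|^2$ with $A:=F'(0)$. For bounded data and a bounded source $G$, the Dirichlet problem for $y_t-D\Delta y=F(y)+G$ has a unique solution, which is bounded on bounded time intervals and continuous in time with values in $L^2(\Omega)^n$. The semigroup $e^{tD\Delta}$ is a contraction of $L^\infty(\Omega)^n$. By Duhamel's formula and Gronwall's lemma, two solutions $y,\widetilde y$ with sources $G,\widetilde G$ satisfy
\begin{equation}\label{stab}
\|y(t)-\widetilde y(t)\|_\infty\le C\big(\|y(0)-\widetilde y(0)\|_\infty+t\|G-\widetilde G\|_\infty\big),\qquad 0\le t\le1 .
\end{equation}
Sub-section \ref{subimpulse} selects the impulse, and sub-section \ref{subiter} carries out the iteration. From now on, $K$ and $\beta$ are those of Theorem \ref{thfast}.

\subsection{An impulse that removes the low frequencies}\label{subimpulse}

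Let $(\varphi_j)_{j\ge1}$ be an orthonormal basis of $L^2(\Omega)$ made of Dirichlet eigenfunctions of $-\Delta$, with eigenvalues $\lambda_j$. Let $\mathcal E_\lambda$ be the span of the $\varphi_j$ with $\lambda_j\le\lambda^2$. We write $\Pi_\lambda$ for the orthogonal projection onto $\mathcal E_\lambda$, applied componentwise to vector functions. We need the spectral inequality of \cite{LR,LZ}. It is proved in \cite[Theorem 3]{AEWZ} for a class of domains that contains all bounded $C^1$ domains.

\begin{lem}\label{lemspectral}
For every ball $B\Subset\Omega$ there is $C>0$ such that
$$\|\varphi\|_{L^2(\Omega)}\le Ce^{C\lambda}\|\varphi\|_{L^2(B)}\qquad\text{for all }\lambda>0\text{ and }\varphi\in\mathcal E_\lambda .$$
\end{lem}

\begin{lem}\label{lemimpulse}
There is $C_1>0$ such that, for every $\lambda\ge1$ and every $y_0\in L^\infty(\Omega)^n$, there exists $a\in C_c^\infty(\omega_0)^n$ with
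$$\Pi_\lambda(y_0-a)=0,\qquad \|a\|_{C^K}\le e^{C_1\lambda}\|y_0\|_\infty .$$
\end{lem}

\noindent\textbf{Proof of Lemma \ref{lemimpulse}.}
Take $\sigma\in C_c^\infty(\omega_0;[0,1])$ equal to $1$ on some ball. By Lemma \ref{lemspectral}, the symmetric operator $\varphi\mapsto\Pi_\lambda(\sigma\varphi)$ on $\mathcal E_\lambda$ is bounded below by $e^{-C\lambda}$. So there is $\varphi\in\mathcal E_\lambda^n$ such that $\Pi_\lambda(\sigma\varphi)=\Pi_\lambda y_0$ and $\|\varphi\|_{L^2}\le e^{C\lambda}\|y_0\|_{L^2}$. Put $a:=\sigma\varphi$, and fix an integer $l$ with $2l>K+N/2$. Interior elliptic regularity and the Sobolev embedding give
$$\|a\|_{C^K}\le C\sum_{j=0}^l\|\Delta^j\varphi\|_{L^2(\Omega)}\le C\lambda^{2l}\|\varphi\|_{L^2(\Omega)},$$
and the lemma follows.\qed

\subsection{Iteration and proof of Theorem \ref{main}}\label{subiter}

\begin{lem}\label{lemcycle}
There are $\eta_*\in(0,1)$ and $C_2>0$ with the following property. If $0<\eta\le\eta_*$ and $\|y_0\|_\infty\le\eta$, then there exist a positive time $T_\eta\le C_2/\log(1/\eta)$ and a control $h$ on $(0,T_\eta)$ such that the solution of \eqref{sys} issued from $y_0$ satisfies
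$$\|y(T_\eta)\|_\infty\le\eta^{1+\beta/4},\qquad \|y\|_\infty+\|h\|_\infty\le\eta^{\beta/2}.$$
\end{lem}

\noindent\textbf{Proof of Lemma \ref{lemcycle}.}
Let $d:=\min_id_i$ and
$$\lambda:=\frac{\beta\log(1/\eta)}{4C_1},\qquad
\tau:=\frac{2\log(1/\eta)}{d\lambda^2}=\frac{32\,C_1^2}{d\beta^2\log(1/\eta)},\qquad
\widetilde\eta:=e^{C_1\lambda}\eta=\eta^{1-\beta/4}.$$
For small $\eta$, we have $\lambda\ge1$ and $\tau\le1$, and Theorem \ref{thfast} applies with $\widetilde\eta$ in place of $\eta$.

\emph{Step 1: the fast phase.} Let $a$ be given by Lemma \ref{lemimpulse}, so that $\|a\|_{C^K}\le\widetilde\eta$. Let $t_*\le\widetilde\eta^{\,\beta}$, $z$, $h$ and $q$ be given by Theorem \ref{thfast}. We use the control $h$ on $(0,t_*)$. The function
$$\zeta^0(t):=e^{tD\Delta}(y_0-a)$$
satisfies $\|\zeta^0\|_\infty\le2\widetilde\eta$ and $\Pi_\lambda\zeta^0(t)=0$. The sum $\widetilde y:=z+\zeta^0$ starts at $y_0$ and satisfies the Dirichlet condition. By \eqref{defect},
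$$\widetilde y_t-D\Delta\widetilde y=F(\widetilde y)+(h1_\omega,0)+\big[(0,q)+F(z)-F(z+\zeta^0)\big].$$
The bracket is bounded by $C\widetilde\eta$. Hence \eqref{stab} gives $\|y-\widetilde y\|_\infty\le Ct_*\widetilde\eta\le C\widetilde\eta^{\,1+\beta}$. Since $\|z(t_*)\|_\infty\le\widetilde\eta^{\,2}$, we obtain
\begin{equation}\label{afterfast}
\|y(t_*)-\zeta^0(t_*)\|_\infty\le C\widetilde\eta^{\,1+\beta}.
\end{equation}
During this phase, $\|y\|_\infty+\|h\|_\infty\le C\widetilde\eta^{\,\beta}$.

\emph{Step 2: the free phase.} We take $h=0$ on $(t_*,t_*+\tau)$. Let $\zeta$ be the solution on $[0,\tau]$ of the Dirichlet problem
$$\zeta_t-D\Delta\zeta=A\zeta,\qquad \zeta(0)=\zeta^0(t_*).$$
Then $\|\zeta\|_\infty\le C\widetilde\eta$, so $|A\zeta-F(\zeta)|\le C\widetilde\eta^{\,2}$. By \eqref{stab} and \eqref{afterfast},
\begin{equation}\label{free}
\|y(t_*+t)-\zeta(t)\|_\infty\le C\widetilde\eta^{\,1+\beta},\qquad 0\le t\le\tau .
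\end{equation}
Write $\zeta(0)=\sum_{\lambda_j>\lambda^2}\xi_j\varphi_j$ with $\xi_j\in\R^n$. Then
$$\zeta(\tau)=\sum_{\lambda_j>\lambda^2}e^{\tau(A-\lambda_jD)}\xi_j\,\varphi_j .$$
The Euclidean energy estimate bounds the norm of $e^{\tau(A-\lambda_jD)}$ by $Ce^{-d\lambda_j\tau}$. We can thus write $\zeta(\tau)=e^{(d\tau/2)\Delta}\zeta^\sharp$, where
$$\|\zeta^\sharp\|_{L^2}\le Ce^{-d\lambda^2\tau/2}\,\widetilde\eta=C\eta\widetilde\eta .$$
The Dirichlet heat semigroup satisfies $\|e^{t\Delta}\|_{L^2\to L^\infty}\le Ct^{-N/4}$. Together with \eqref{free}, this yields
$$\|y(t_*+\tau)\|_\infty\le C\widetilde\eta^{\,1+\beta}+C\tau^{-N/4}\eta\widetilde\eta
\le C\eta^{1+\beta/2}+C\big(\log(1/\eta)\big)^{N/4}\eta^{7/4}.$$
The right-hand side is at most $\eta^{1+\beta/4}$ for small $\eta$. Over both phases, $\|y\|_\infty+\|h\|_\infty\le C\widetilde\eta^{\,\beta}\le C\eta^{3\beta/4}$. Finally, $T_\eta:=t_*+\tau$ is at most $C_2/\log(1/\eta)$.\qed

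\noindent\textbf{Proof of Theorem \ref{main}.}
We may assume that $\eta:=\|y_0\|_\infty>0$. If the constant $C$ in the statement is large enough, then
$$\eta\le\eta_*,\qquad \log(1/\eta)\ge\frac{C_2(1+4/\beta)}{T}.$$
Apply Lemma \ref{lemcycle} successively with the parameters $\eta_j:=\eta^{(1+\beta/4)^j}$, $j\ge0$. The total duration is
$$T^*:=\sum_{j\ge0}T_{\eta_j}\le\frac{C_2}{\log(1/\eta)}\sum_{j\ge0}(1+\beta/4)^{-j}=\frac{C_2(1+4/\beta)}{\log(1/\eta)}\le T.$$
Extend the resulting control by zero on $(T^*,T)$. Both the control and the state are bounded by $\eta^{\beta/2}$ on $(0,T^*)$. After $j$ cycles, the norm of the state is at most $\eta_j$. By continuity in $L^2$, $y(T^*)=0$, and $y$ remains zero afterwards. Since $|y|\le1$, the truncation of $F$ has no effect. Increasing $C$ so that $2\eta^{\beta/4}\le1$, we get the theorem with $\theta=\beta/4$. The assertion on the constants follows from the convention made at the start of section \ref{sectraj}.\qed

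\section{Cascade systems}\label{seccascade}

In this section $F$ is not truncated, and $\mathbf e_1,\dots,\mathbf e_n$ is the canonical basis of $\R^n$.

\subsection{Small data: proof of Theorem \ref{thcascade}}

\emph{Step 1: sufficiency and cost.} Assume (a). There are smooth functions $b_i$ and $b_{ij}$, with $b_i(0)\ne0$, such that
\begin{equation}\label{decomp}
F_1=\sum_{j\ge1}y_jb_{1j}(y),\qquad F_i=y_{i-1}^{k_i}b_i(y_{i-1})+\sum_{j\ge i}y_jb_{ij}(y)\quad(i\ge2).
\end{equation}
Take $r_1:=2$ and $r_i:=k_ir_{i-1}+1$. These weights increase with $i$, so (H1) holds with $P_i=b_i(0)y_{i-1}^{k_i}$. Since $k_i$ is odd, $P_i$ takes both signs, and Lemma \ref{lemblock} in the appendix gives (H2). Theorem \ref{main} now yields (b).

For $0<\rho\le1$, let $\Gamma_\rho y:=(\rho^{\kappa_i}y_i)_{1\le i\le n}$ and $F^\rho(y):=\Gamma_\rho^{-1}F(\Gamma_\rho y)$. By \eqref{decomp},
$$F_i^\rho=y_{i-1}^{k_i}b_i(\rho^{\kappa_{i-1}}y_{i-1})+\sum_{j\ge i}\rho^{\kappa_j-\kappa_i}y_jb_{ij}(\Gamma_\rho y),$$
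where the first term is absent for $i=1$. All the $F^\rho$ have the same principal part. Since $\kappa_j\ge\kappa_i$ for $j\ge i$, each of their derivatives is bounded on $\{|y|\le2\}$ uniformly in $\rho$. Theorem \ref{main} therefore applies to them with the same radius $\delta_T:=e^{-C(1+1/T)}$.

Let $0<[y_0]\le\delta_T$ and take $\rho:=[y_0]/\delta_T$. Then $\|\Gamma_\rho^{-1}y_0\|_\infty\le\delta_T$. Hence some $\widetilde h$ with $\|\widetilde h\|_\infty\le1$ steers $\Gamma_\rho^{-1}y_0$ to $0$ for the nonlinearity $F^\rho$. The control $h:=\rho\widetilde h$ steers $y_0$ to $0$ for $F$ and satisfies \eqref{cost}.

\emph{Step 2: a duality identity.} We no longer assume (a). Fix $i\ge2$ and let $y_0:=\eta\varphi_1\mathbf e_i$, where $\varphi_1>0$ and $\eta\ne0$. Suppose that $T\le1$ and that $|\eta|,\|h\|_\infty\le\delta_0$. If $\delta_0$ is small, the solution exists on $[0,T]$ and
\begin{equation}\label{apriori}
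\|y\|_\infty\le C(|\eta|+\|h\|_\infty)\le1 .
\end{equation}
The vector $w:=(y_i,\dots,y_n)$ then solves
$$w_t-D'\Delta w=\big(\gamma_i(y_{i-1}),0,\dots,0\big)+\mathcal M(t,x)w,$$
where $D':=\mathrm{diag}(d_i,\dots,d_n)$ and $\|\mathcal M\|_\infty\le C$. Let $\psi=(\psi_i,\dots,\psi_n)$ solve the backward Dirichlet problem
$$-\psi_t-D'\Delta\psi=\mathcal M^{\mathsf T}\psi,\qquad \psi(T)=(\varphi_1,0,\dots,0).$$
The heat semigroup preserves positivity, and $e^{t\Delta}\varphi_1=e^{-\lambda_1t}\varphi_1$. Iterating Duhamel's formula, we get $|\psi(t,x)|\le C\varphi_1(x)$. One more application of that formula gives
$$\big|\psi_i(t,x)-e^{-d_i\lambda_1(T-t)}\varphi_1(x)\big|\le C(T-t)\varphi_1(x).$$
So there is $T_0>0$, independent of $\eta$ and $h$, such that $\varphi_1/2\le\psi_i\le2\varphi_1$ when $T\le T_0$. If $y(T)=0$, duality gives
\begin{equation}\label{duality}
\eta\int_\Omega\varphi_1\psi_i(0)\,dx+\int_0^T\!\!\int_\Omega\gamma_i(y_{i-1})\psi_i\,dx\,dt=0 .
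\end{equation}

\emph{Step 3: necessity and optimality.} Let $T\le T_0$. Suppose that $\gamma_i\ge0$ near $0$, and take $\eta>0$. If $\delta_0$ is small, \eqref{apriori} shows that the left-hand side of \eqref{duality} is positive. Hence $y(T)\ne0$. If $\gamma_i\le0$ near $0$, take $\eta<0$. This proves the last assertion of the theorem, and shows that (b) fails if $k_i$ is even.

For every integer $k$ with $1\le k\le k_i$, identity \eqref{duality} implies
\begin{equation}\label{lower}
|\eta|\le C_k\,T\,\|y_{i-1}\|_\infty^k .
\end{equation}
Suppose that $k_i=\infty$ and that (b) holds. By \eqref{apriori} and \eqref{lower}, $|\eta|\le C_k(|\eta|+|\eta|^\theta)^k$ for every $k$ and all small $\eta$. This is false for large $k$. Thus (b) implies (a).

Finally, assume (a). For $j\ge2$, Gronwall's lemma applied to $(y_j,\dots,y_n)$ gives
$$\|y_j\|_\infty\le C\big(|\eta|+\|y_{j-1}\|_\infty^{k_j}\big).$$
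Starting from \eqref{apriori}, we obtain $\|y_j\|_\infty\le C(|\eta|+\|h\|_\infty^{\kappa_j})$ by induction. Then \eqref{lower} with $k=k_i$ yields $|\eta|\le CT(|\eta|+\|h\|_\infty^{\kappa_i})$. For small $T$, it follows that $\|h\|_\infty\ge c|\eta|^{1/\kappa_i}$ with $c>0$. So the exponent $1/\kappa_i$ cannot be increased.\qed

\subsection{Large data: proofs of Theorem \ref{thglobal} and Corollary \ref{corglobal}}

\noindent\textbf{Proof of Theorem \ref{thglobal}.}
Let $\mathcal A_i$ be the set of final states $y(T')$ of the bounded solutions issued from $y_0$ with bounded controls $H_11_\omega,\dots,H_i1_\omega$ in the first $i$ equations. By assumption, $0\in\mathcal A_n$. We shall prove that
\begin{equation}\label{inclusion}
\mathcal A_i\subset\overline{\mathcal A_{i-1}}\qquad(2\le i\le n),
\end{equation}
where the closure is taken in $L^\infty(\Omega)^n$. It will follow that $0\in\overline{\mathcal A_1}$. One control then makes $y(T')$ as small as we wish, and Theorem \ref{thcascade} applies on $[T',T]$.

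Let $y$ be a solution with controls $H_1,\dots,H_i$. Let $\mathcal K$ be a compact set containing the values of $(y_i,\dots,y_n)$, and let $M$ be a bound for $|F_i(y)|+|H_i|$. By surjectivity, continuity and compactness, there is $L>0$ such that
$$F_i([-L,L],w)\supset[-M,M]\qquad\text{for all }w\in\mathcal K.$$
The smallest $s\in[-L,L]$ with $F_i(s,w)=c$ is a lower semicontinuous, hence Borel, function of $(w,c)\in\mathcal K\times[-M,M]$. Consequently there is a bounded measurable function $\zeta$, equal to zero outside $(0,T')\times\omega$, such that
$$F_i(y+\zeta\mathbf e_{i-1})=F_i(y)+H_i1_\omega .$$
Choose $\zeta_l\in C_c^\infty((0,T')\times\omega)$, uniformly bounded and converging to $\zeta$ almost everywhere. Put $y^l:=y+\zeta_l\mathbf e_{i-1}$. This function has the same initial, boundary and final values as $y$.

The function $y^l$ satisfies the equations of index $j>i$, since they do not involve $y_{i-1}$. It satisfies those of index $j<i$ with new bounded controls $H_j^l1_\omega$, since $\zeta_l$ is smooth and supported in $\omega$. It satisfies the $i$-th equation with no control, but with the source
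$$q_l:=F_i(y+\zeta\mathbf e_{i-1})-F_i(y+\zeta_l\mathbf e_{i-1}).$$
By dominated convergence, $q_l\to0$ in $L^p((0,T')\times\Omega)$ for every finite $p$. Fix $p>1+N/2$.

Truncate $F$ outside the ball of radius $1+\sup_l\|y^l\|_\infty$. Let $\widetilde y^{\,l}$ be the solution of the truncated system issued from $y_0$, with the controls $H_1^l,\dots,H_{i-1}^l$ and no other source. The controls cancel in the equation for $\widetilde y^{\,l}-y^l$. The bound $\|e^{t\Delta}\|_{L^p\to L^\infty}\le Ct^{-N/(2p)}$ and Gronwall's lemma therefore give
$$\sup_{0\le t\le T'}\|\widetilde y^{\,l}(t)-y^l(t)\|_\infty\le C\|q_l\|_{L^p},$$
with $C$ independent of $l$. For large $l$, $\widetilde y^{\,l}$ thus solves the original system. Hence $\widetilde y^{\,l}(T')\in\mathcal A_{i-1}$ and $\widetilde y^{\,l}(T')\to y(T')$. This proves \eqref{inclusion}.\qed

\noindent\textbf{Proof of Corollary \ref{corglobal}.}
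Solving the equations one after the other shows that all solutions are global. We use the following case of the null controllability theorem of Fern\'andez-Cara and Zuazua \cite{FZ}. If $\ell$ is smooth and globally Lipschitz with $\ell(0)=0$, then for the Dirichlet problem $w_t-d\Delta w=\ell(w)+H1_\omega$, every bounded datum is steered to $0$, in any positive time, by some $H\in L^\infty$.

Assume that the $\gamma_i$ are onto, and split $(0,T/2)$ into $n$ intervals. On the $i$-th one, use only $H_i$, and steer $y_i$ to $0$. The components $y_1,\dots,y_{i-1}$ are already zero and remain so. The scalar result therefore applies to $y_i$. In this way $n$ controls steer $y_0$ to $0$ in time $T/2$, and Theorem \ref{thglobal} concludes.

Conversely, if $\gamma_i$ is not onto, it is bounded on one side, say $\gamma_i\ge-M$ with $M>0$. Write $\ell_i(y_i)=b(t,x)y_i$ with $|b|\le L$, where $L$ is a Lipschitz constant of $\ell_i$. Take $y_{0,i}=R\varphi_1$ with $R>0$. By linearity and the comparison principle,
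$$y_i(T)\ge Re^{-(L+d_i\lambda_1)T}\varphi_1-MTe^{LT}$$
for every control. Hence $y_i(T)\ne0$ if $R$ is large.\qed

\section{Appendix: A test for assumption (H2)}

By \eqref{scaling}, (H2) holds as soon as all the states near $0$ can be reached from $0$ and steered to $0$. Lie bracket criteria such as that of \cite{Sussmann} can therefore be used to check it. The following elementary test is enough for the systems mentioned in this paper.

\begin{lem}\label{lemblock}
Split $y$ into blocks $y^1=u,\ y^2,\dots,y^l$, and suppose that \eqref{ode} has the form
$$\dot y^j=P^j(y^{j-1}),\qquad 2\le j\le l .$$
Then {\rm(H2)} holds if and only if, for each $j$, no nonzero linear form is nonnegative on the range of $P^j$.
\end{lem}

\noindent\textbf{Proof of Lemma \ref{lemblock}.}
Such a form, applied to $y^j$, would be nondecreasing in time. The condition is thus necessary.

Conversely, the condition means that the range of each $P^j$ generates the whole target space as a convex cone. In particular, there are points $c_1,\dots,c_k$ such that every vector of the last block has the form $\sum_it_iP^l(c_i)$ with $t_i\ge0$. If $l=2$, it suffices to take $u=c_i$ for a time $t_i$, successively.

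Let $l\ge3$. By induction, the subsystem for $(y^2,\dots,y^{l-1})$ is controllable. The points $(0,\dots,0,c_i)$ are equilibria of this subsystem for $u=0$. Fix a control that leads the subsystem from its initial state to its target through all these points, and insert a pause of length $t_i$ at the $i$-th one. The final value of $y^l$ is then a fixed vector plus $\sum_it_iP^l(c_i)$, so it can be prescribed arbitrarily.\qed

For \eqref{example}, take $r=(2,7,11,19)$ and the blocks $u$, $(v_1,v_2)$, $v_3$. Every nontrivial combination of $u^3$ and $u^5$ takes both signs, and so does $v_1v_2$. Hence Theorem \ref{main} applies.

Consider next the cascade \eqref{cascade} with complex unknowns and a complex control, where $F_i=y_{i-1}^{k_i}+R_iy_i$ for $i\ge2$ and the integers $k_i\ge1$ are arbitrary. Give the real and imaginary parts of $y_i$ the same weight $r_i$, with $r_1=2$ and $r_i=k_ir_{i-1}+1$. The map $w\mapsto w^{k_i}$ sends $\C$ onto $\C$, so Theorem \ref{main} applies again. For $n=2$ and $k_2=2$, this is the complex-valued theorem of \cite{CGR}.

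\begin{thebibliography}{99}

\bibitem{AS} A.~A. Agrachev and A.~V. Sarychev, Navier--Stokes equations: controllability by means of low modes forcing, \emph{J. Math. Fluid Mech.} 7 (2005), 108--152.

\bibitem{ABDG} F. Ammar-Khodja, A. Benabdallah, C. Dupaix and M. Gonz\'alez-Burgos, A Kalman rank condition for the localized distributed controllability of a class of linear parabolic systems, \emph{J. Evol. Equ.} 9 (2009), 267--291.

\bibitem{AEWZ} J. Apraiz, L. Escauriaza, G. Wang and C. Zhang, Observability inequalities and measurable sets, \emph{J. Eur. Math. Soc.} 16 (2014), 2433--2475; arXiv:1202.4876.

\bibitem{BP} R. Buffe and K.~D. Phung, A spectral inequality for degenerate operators and applications, \emph{C. R. Math. Acad. Sci. Paris} 356 (2018), 1131--1155.

\bibitem{Coron92} J.-M. Coron, Global asymptotic stabilization for controllable systems without drift, \emph{Math. Control Signals Systems} 5 (1992), 295--312.

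\bibitem{CoronBook} J.-M. Coron, \emph{Control and Nonlinearity}, Math. Surveys Monogr. 136, Amer. Math. Soc., 2007.

\bibitem{CGMR} J.-M. Coron, S. Guerrero, P. Martin and L. Rosier, Homogeneity applied to the controllability of a system of parabolic equations, \emph{Proc. European Control Conference} (Linz, 2015), 2470--2475.

\bibitem{CGR} J.-M. Coron, S. Guerrero and L. Rosier, Null controllability of a parabolic system with a cubic coupling term, \emph{SIAM J. Control Optim.} 48 (2010), 5629--5653; arXiv:1002.0247.

\bibitem{CG} J.-M. Coron and J.-P. Guilleron, Control of three heat equations coupled with two cubic nonlinearities, \emph{SIAM J. Control Optim.} 55 (2017), 989--1019; arXiv:1611.08158.

\bibitem{FZ} E. Fern\'andez-Cara and E. Zuazua, Null and approximate controllability for weakly blowing up semilinear heat equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 17 (2000), 583--616.

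\bibitem{GP} M. Gonz\'alez-Burgos and R. P\'erez-Garc\'{\i}a, Controllability results for some nonlinear coupled parabolic systems by one control force, \emph{Asymptot. Anal.} 46 (2006), 123--162.

\bibitem{GT} M. Gonz\'alez-Burgos and L. de Teresa, Controllability results for cascade systems of $m$ coupled parabolic PDEs by one control force, \emph{Port. Math.} 67 (2010), 91--113.

\bibitem{Hermes} H. Hermes, Nilpotent and high-order approximations of vector field systems, \emph{SIAM Rev.} 33 (1991), 238--264.

\bibitem{LB} K. Le Balc'h, Null-controllability of two species reaction-diffusion system with nonlinear coupling: a new duality method, \emph{SIAM J. Control Optim.} 57 (2019), 2541--2573; arXiv:1802.09187.

\bibitem{LBT} K. Le Balc'h and T. Takahashi, Null-controllability of cascade reaction-diffusion systems with odd coupling terms, \emph{Ann. Math. Blaise Pascal} 31 (2024), 239--271.

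\bibitem{LR} G. Lebeau and L. Robbiano, Contr\^ole exact de l'\'equation de la chaleur, \emph{Comm. Partial Differential Equations} 20 (1995), 335--356.

\bibitem{LZ} G. Lebeau and E. Zuazua, Null-controllability of a system of linear thermoelasticity, \emph{Arch. Rational Mech. Anal.} 141 (1998), 297--329.

\bibitem{Marbach} F. Marbach, Time-iteration methods for controllability, arXiv:2602.19272 (2026).

\bibitem{PWX} K.~D. Phung, G. Wang and Y. Xu, Impulse output rapid stabilization for heat equations, \emph{J. Differential Equations} 263 (2017), 5012--5041.

\bibitem{Sontag} E.~D. Sontag, Finite-dimensional open-loop control generators for nonlinear systems, \emph{Internat. J. Control} 47 (1988), 537--556.

\bibitem{Sussmann} H.~J. Sussmann, A general theorem on local controllability, \emph{SIAM J. Control Optim.} 25 (1987), 158--194.

\end{thebibliography}

\end{document}
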